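\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}

\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{claim}[subsection]{Claim}

\newcommand{\nc}{\newcommand}
\nc{\BA}{\mathbb{A}} \nc{\BC}{\mathbb{C}} \nc{\BG}{\mathbb{G}}
\nc{\BH}{\mathbb{H}} \nc{\BP}{\mathbb{P}} \nc{\BQ}{\mathbb{Q}}
\nc{\BR}{\mathbb{R}} \nc{\BZ}{\mathbb{Z}}
\nc{\CA}{\mathcal{A}} \nc{\CB}{\mathcal{B}} \nc{\CC}{\mathcal{C}}
\nc{\CE}{\mathcal{E}} \nc{\CF}{\mathcal{F}} \nc{\CG}{\mathcal{G}}
\nc{\CH}{\mathcal{H}} \nc{\CL}{\mathcal{L}} \nc{\CM}{\mathcal{M}}
\nc{\CO}{\mathcal{O}} \nc{\CP}{\mathcal{P}} \nc{\CR}{\mathcal{R}}
\nc{\CT}{\mathcal{T}} \nc{\CU}{\mathcal{U}} \nc{\CV}{\mathcal{V}}
\nc{\CW}{\mathcal{W}} \nc{\CX}{\mathcal{X}} \nc{\CY}{\mathcal{Y}}
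\nc{\CZ}{\mathcal{Z}} \nc{\fZ}{\mathfrak{Z}} \nc{\fm}{\mathfrak{m}}
\nc{\bt}{\mathbf{t}} \nc{\tM}{\widetilde{M}} \nc{\tT}{\widetilde{\CT}}
\nc{\pD}{{}^p\!D} \nc{\e}{\varepsilon}
\DeclareMathOperator{\Mor}{Mor} \DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Pic}{Pic} \DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Sym}{Sym} \DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext} \DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Coh}{Coh} \DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\low}{low} \DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch} \DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\St}{St}

\begin{document}

\title[Spaces of curves on moduli of vector bundles]{\large{\textbf{SPACES OF CURVES ON MODULI OF VECTOR BUNDLES}}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We prove the Cohen--Jones--Segal conjecture, with rational coefficients, for the moduli space $N$ of stable bundles of rank $r$ and fixed determinant of coprime degree on a curve of genus $g \geq 2$. Outside an explicit thin set, algebraic maps from any curve to $N$ have the same homology as continuous maps, in a range that tends to infinity with the degree. The proof goes through Hecke correspondences between moduli spaces of framed sheaves on a product of two curves.
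\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

\medskip

\noindent Let $B$ be a smooth connected projective curve over $\BC$, and let $N$ be a smooth Fano variety with $H_2(N,\BZ) = \BZ$. This paper is about the inclusion:
\begin{equation}
\label{eqn:inclusion}
\Mor_\kappa(B,N) \hookrightarrow \Map_\kappa(B,N)
\end{equation}
of the space of algebraic maps of degree $\kappa$ into the space of continuous maps of the same degree. When $N$ is a projective space, Segal \cite{Se} showed that \eqref{eqn:inclusion} is a homology isomorphism in a range which tends to infinity with $\kappa$. The expectation that this persists for other Fano varieties goes back to \cite{CJS}, and is known as the \textbf{Cohen--Jones--Segal conjecture}. It is a topological counterpart of Manin's conjecture (see \cite{DLTT}), and as in the latter, one first discards a thin set of maps, which accounts for the accumulating components of $\Mor_\kappa(B,N)$ (see \cite{LT}). Our target will be:
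$$
N = \Big\{ \text{stable bundles } V \text{ on } C \text{ of rank } r, \text{ with } \det V \cong \Lambda \Big\}
$$
where $C$ is a smooth connected projective curve of genus $g$, and $\Lambda$ is a line bundle of degree $d$. Throughout the paper, we work under:
$$
\textbf{Assumption A:} \qquad g \geq 2, \qquad r \geq 2, \qquad \gcd(r,d) = 1
$$
Then $N$ is a smooth, simply connected Fano variety with $H_2(N,\BZ) = \BZ$, and there is a universal bundle $\CE$ on $N \times C$. To define the thin set, consider the variety of pairs $F \subset V$, where $V \in N$ and $F$ is a proper non-zero subbundle such that:
\begin{equation}
\label{eqn:thin}
\chi(F,V/F) \leq 0, \qquad \text{i.e.} \qquad \mu(V/F) - \mu(F) \leq g-1
\end{equation}
Only finitely many ranks and degrees of $F$ occur. The variety of pairs is smooth of dimension $\dim N + \chi(F,V/F) \leq \dim N$, and $\det F$ maps it smoothly to $\Pic(C)$. Let $P$ be its closure in the relative Quot scheme, and $P \rightarrow \bar{P} \rightarrow N$ the Stein factorization. A map $B \rightarrow N$ is called \textbf{exceptional} if it lifts to $\bar{P}$. Since $\bar{P} \rightarrow N$ is finite, this is a closed condition, and we write:
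$$
\Mor^\circ_\kappa(B,N) \subset \Mor_\kappa(B,N)
$$
for the open subscheme of non-exceptional maps.

\begin{theorem}
\label{thm:main}
For any $B$ and any $n > 0$, the following hold for all large enough $\kappa$. The scheme $\Mor^\circ_\kappa(B,N)$ is irreducible of the expected dimension, and:
$$
H_i(\Mor^\circ_\kappa(B,N),\BQ) \longrightarrow H_i(\Map_\kappa(B,N),\BQ)
$$
is an isomorphism for all $i<n$. The same isomorphism holds for the spaces of maps which send a given point $b \in B$ to a given point $y \in N$.
\end{theorem}

\noindent When $g=r=2$, the varieties $N$ are the smooth intersections of two quadrics in $\BP^5$, and $P = \bar{P}$ is the universal line, a $\BP^1$--bundle over the Jacobian of $C$ (\cite{NR}). Thus:

\begin{corollary}
Let $N \subset \BP^5$ be a smooth intersection of two quadrics. The space of degree $\kappa$ maps $\BP^1 \rightarrow N$ whose image is not a line has the rational homology of $\Map_\kappa(S^2,N)$, in a range which tends to infinity with $\kappa$.
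\end{corollary}

\noindent Segal's theorem has been extended to flag varieties \cite{BHMM}, to toric varieties \cite{Gu}, and to certain other varieties on which a solvable group has an open orbit \cite{BHM}. More recently, the bar complex method has reached del Pezzo surfaces of degrees 5 and 4 (\cite{DT, DLTT}), and a geometric circle method has been applied to affine hypersurfaces of low degree \cite{BS}. For our $N$, the irreducible components of $\Mor_\kappa(\BP^1,N)$ were studied by Castravet \cite{Ca} in rank 2, and by Mustopa and Teixidor i Bigas \cite{MT} in any rank. In general there are several of them, some of dimension greater than expected. We are not aware of an earlier proof of homological stability for any value of $(g,r)$.

\medskip

\noindent A map $B \rightarrow N$ gives a bundle on the surface $S = B \times C$ which is stable on every fiber $C_t = \{t\} \times C$. We relax this to torsion free sheaves, and remember a framing on finitely many fibers. The argument then has the following shape:
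\begin{multline*}
\text{a Lefschetz theorem for sheaves on } S \ \text{(Theorem \ref{thm:vanish})} \\
\Rightarrow \quad \text{the stable cohomology of framed sheaves (Theorem \ref{thm:framed})}
\quad \Rightarrow \quad \text{Theorem \ref{thm:main}}
\end{multline*}
Theorem \ref{thm:framed} is a framed relative of the conjectures of Atiyah--Jones \cite{AJ} and Coskun--Woolf \cite{CW}. For unframed bundles, Taubes \cite{Ta} determined the limit as $c_2 \rightarrow \infty$, Hurtubise and Milgram \cite{HM} treated ruled surfaces, and Li \cite{Li2} computed the first two Betti numbers in rank 2 by a Lefschetz argument with theta divisors. Our proof of Theorem \ref{thm:vanish} combines this use of theta divisors with O'Grady's method \cite{OG} of deforming a sheaf by elementary modifications along a curve. The first implication uses the description of Hecke correspondences as projectivizations, found in \cite{ES} in rank 1 and in \cite{Univ, W} in any rank, together with the Serre construction. The second is an inclusion--exclusion over unstable fibers, of the kind used in \cite{GM, Va}.

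\medskip

\noindent Our methods leave the following questions open.

\begin{enumerate}

\item Does Theorem \ref{thm:main} hold with integer coefficients? We use rational coefficients in an essential way from Section \ref{sec:hecke} onward.

\item Is the stable range linear in $\kappa$? Our proof gives no explicit bound, and we draw no conclusions about counting curves over finite fields.

\item Is there an analogous statement for moduli of principal bundles, or when $C$ varies in a family over $B$?

\end{enumerate}

\noindent The Sections are arranged as follows:

\begin{itemize}[leftmargin=*]

\item In Section \ref{sec:adm}, we introduce the class of coefficients for which the Lefschetz theorem is proved. They allow us to treat a framing as a coefficient system.

\item In Section \ref{sec:mod}, we define the moduli stacks of sheaves on $S$, and show that several loci have large codimension. This is where the thin set appears.

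\item In Section \ref{sec:vanish}, we prove the Lefschetz theorem.

\item In Section \ref{sec:hecke}, we use Hecke correspondences to show that the cohomology of the space of framed sheaves is freely generated by tautological classes in low degrees.

\item In Section \ref{sec:maps}, we compare with continuous maps and prove Theorem \ref{thm:main}.

\end{itemize}

\noindent All (co)homology has rational coefficients. Stacks are locally of finite type over $\BC$, with affine stabilizers. A ``complex" is a constructible complex of $\BQ$--vector spaces, bounded on each open substack of finite type (see \cite{LO, Su} for the formalism). Functors on complexes are derived. If $Z$ is locally closed, $\BQ_Z$ denotes its constant sheaf extended by zero. Our reference for moduli of sheaves is \cite{HL}.

\section{Admissible complexes}
\label{sec:adm}

\subsection{}

We write $D^{\geq a}$ and $\pD^{\geq a}$ for the standard and perverse $t$--structures, the latter normalized so that $\BQ_X[\dim X]$ is perverse for smooth $X$. Recall from \cite[\S 4]{BBD} that:

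\begin{itemize}[leftmargin=*]

\item if $f$ is affine, then $f_!$ preserves $\pD^{\geq 0}$ (Artin vanishing). Hence restriction to the zero locus of a function sends $\pD^{\geq 0}$ to $\pD^{\geq -1}$

\item if $f$ is proper with fibers of dimension $\leq a$, then $f_!$ sends $\pD^{\geq 0}$ to $\pD^{\geq -a}$

\item if $\iota$ is a locally closed embedding, then $\iota_*$ and $\iota^!$ preserve $\pD^{\geq 0}$

\item on any $X$, we have $\pD^{\geq 0} \subset D^{\geq -\dim X}$

\end{itemize}

\noindent A scheme has \textbf{virtual dimension} $\geq v$ if it is \'etale locally the zero locus of $a$ functions on a smooth scheme of dimension $\geq v+a$, for some $a$. The notion extends to stacks by means of smooth charts.

\begin{definition}
A complex $K$ on a stack $\CX$ is \textbf{$c$--admissible} if $K \in D^{\geq 0}$ and:
$$
K|_T \in \pD^{\geq v-c}
$$
for every $v$, every scheme $T$ of virtual dimension $\geq v$ and every morphism $T \rightarrow \CX$.
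\end{definition}

\noindent This property is preserved by arbitrary pull-backs, which we omit from the notation.

\begin{lemma}
\label{lem:example}
On a smooth equidimensional stack $\CW$, any complex which lies in $D^{\geq 0} \cap \pD^{\geq \dim \CW - c}$ is $c$--admissible. In particular, constant sheaves are $0$--admissible.
\end{lemma}

\begin{proof} Locally, $T \rightarrow \CW$ lifts to a smooth chart $W$, and $T$ is cut out by $a$ functions in a smooth scheme $T'$. The pull-back of our complex to $T' \times W$ lies in $\pD^{\geq \dim T' + \dim W - c}$, and the graph of $T \rightarrow W$ is locally cut out of $T' \times W$ by $a + \dim W$ functions.
\end{proof}

\begin{lemma}
\label{lem:depth}
Let $K$ be $c$--admissible on a stack $\CX$ of virtual dimension $\geq v$, and let $\CZ \subset \CX$ be closed. Then $H^i(\CX,K) \cong H^i(\CX \backslash \CZ,K)$ for $i < v - c - \dim \CZ - 1$.
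\end{lemma}

\begin{proof} The $!$--restriction of $K$ to $\CZ$ lies in $\pD^{\geq v-c} \subset D^{\geq v - c - \dim \CZ}$.
\end{proof}

\begin{lemma}
\label{lem:push}
Let $\CW$ be a smooth equidimensional stack with affine diagonal, and let $\CW' = [Z/GL_a] \rightarrow \CW$ be representable, with $Z$ an algebraic space of finite type. There is a constant $c'$ such that, for any base change $\pi : \CX' \rightarrow \CX$ of $\CW' \rightarrow \CW$, the functor $\pi_!$ takes $c$--admissible complexes to $(c+c')$--admissible complexes.
\end{lemma}

\begin{proof} As $\pi$ is representable, $\pi_!$ preserves $D^{\geq 0}$. By base change, we may take $\CX = T$ to be a scheme of virtual dimension $\geq v$. Consider $\pi' : T \times_\CW Z \rightarrow T$. The complex $\pi'_!K$ is an iterated extension of the complexes $\pi_!K \otimes H^i_c(GL_a)[-i]$, so its lowest perverse degree exceeds that of $\pi_!K$ by exactly $a^2$. To bound $\pi'_!K$ from below, we may stratify $Z$ and assume that it is smooth and affine. Then $\pi'$ is affine and its source has virtual dimension $\geq v - \dim \CW$, so Artin vanishing applies.
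\end{proof}

\subsection{}
\label{sub:tensor}

For example, let $\CW$ be the stack of coherent sheaves of given rank and degree on a smooth projective curve. Call a constructible sheaf $\CF$ on $\CW$ \textbf{bounded} if its stalks vanish outside an open substack of finite type. Such a sheaf is an iterated extension of local systems on finitely many locally closed substacks of finite type, extended by zero. By Lemma \ref{lem:push}, tensoring with $\CF$ takes $c$--admissible complexes on any stack over $\CW$ to $(c+c')$--admissible ones, where $c'$ depends only on $\CF$.

\subsection{}

If $\CX$ is of finite type and has unipotent stabilizers, then $H^*_c(\CX,K)$ is finite-dimensional, and we set:
$$
\low(\CX,K) = \min \Big\{ i \text{ such that } H^i_c(\CX,K) \neq 0 \Big\} \ \in \ \BZ \sqcup \{\infty\}
$$

\begin{lemma}
\label{lem:low}
The invariant $\low$ has the following properties.

\begin{enumerate}

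\item For any finite stratification $\CX = \bigsqcup \CX_a$, we have $\low(\CX,K) \geq \min_a \low(\CX_a,K)$. If $\CZ$ is closed, then $H^i_c(\CX \backslash \CZ,K) \cong H^i_c(\CX,K)$ for $i < \low(\CZ,K)$.

\item If all fibers of $\CX \rightarrow \CB$ have $\low \geq n$, and the stabilizers of points in the image are unipotent of dimension $\leq a$, then $\low(\CX,K) \geq n - 2a$.

\item Passing to a $G$--torsor over $\CX$ increases $\low$ by exactly $\dim G$ if $G$ is connected reductive, and by exactly $2\dim G$ if $G$ is unipotent.

\item If $\CX$ is an affine scheme of virtual dimension $\geq v$ and $K$ is $c$--admissible, then $\low(\CX,K) \geq v-c$.

\end{enumerate}
\end{lemma}

\begin{proof} Part (1) is the long exact sequence of a pair, and (4) is Artin vanishing. Part (3) follows from the Leray spectral sequence, since the stated number is the lowest degree of $H_c^*(G)$. Part (2) follows from base change and the Leray spectral sequence, after stratifying the image into gerbes over schemes.
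\end{proof}

\section{The moduli stacks of sheaves}
\label{sec:mod}

\subsection{}

Write $B_x = B \times \{x\}$, and let $g_B$ be the genus of $B$. Degrees, slopes and stability on $S$ will refer to the ample class:
$$
H = C_t + rB_x
$$
Fix $e \in \{0,...,r-1\}$. Let $\CT_k$ be the stack of torsion free sheaves $E$ on $S$ of rank $r$, with $c_2(E) = k$ and determinant in the subvariety $\Pic^e(B) \times \{\Lambda\}$ of $\Pic(S)$. By deformation theory, it has virtual dimension $\geq -\chi(E,E) - g = 2rk + O(1)$. It contains the open substacks of finite type:
$$
\CM_k = \{E \text{ slope semistable}\} \quad \subset \quad \CT_k^\beta = \{\mu_{\max}(E) \leq \mu(E) + \beta\}
$$
for all $\beta \geq 0$. Since $\deg E = d + re$ is coprime to $r$, all sheaves in $\CM_k$ are slope stable, and $\CM_k \cong M_k \times B\BG_m$ for a projective scheme $M_k$.

Let $\CU_k \subset \CT_k$ be the open substack of sheaves whose restriction to every $C_t$ is a stable bundle. These are the bundles $(f \times \text{Id})^*\CE \otimes L$, for $f : B \rightarrow N$ and $L \in \Pic(B)$. Given $\kappa = \deg f$, one value of $\deg L$ yields $e \in \{0,...,r-1\}$, and then:
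\begin{equation}
\label{eqn:u}
\CU_k \cong \Mor_\kappa(B,N) \times \Pic^{\deg L}(B) \times B\BG_m
\end{equation}
where $2rk = \deg f^*T_N + O(1)$ by Riemann--Roch. Thus $k \rightarrow \infty$ as $\kappa \rightarrow \infty$. We write $\CU_k^\circ \subset \CU_k$ for the open substack which corresponds to $\Mor_\kappa^\circ(B,N)$.

\subsection{}

Let $\CY$ be the stack of all coherent sheaves on $C$ of rank $r$ with determinant isomorphic to $\Lambda$. It is smooth and irreducible, and contains $N \times B\BG_m$ as an open substack. Sheaves with torsion have codimension $\geq r$, and unstable bundles have codimension $\geq (r-1)(g-1)+1$. Therefore:
\begin{equation}
\label{eqn:codim}
\CY \backslash (N \times B\BG_m) \quad \text{has codimension} \geq 2
\end{equation}
For a finite set $\bt \subset B$, restriction to the curve $D = \bt \times C$ gives $\ev_\bt : \CT_k \rightarrow \CY^\bt$. Given $J \geq 0$, choose a line bundle $L_J$ such that $L_J(-K_S-D)$ has a non-zero section whenever $|\bt| \leq J$, and consider the open substack:
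$$
\CG_k^J = \Big\{ E \in \CM_k \text{ with no non-zero traceless map } E \rightarrow E \otimes L_J \Big\}
$$
On it, the traceless part of $\Ext^2(E,E(-D))$ vanishes by Serre duality. Hence $\CG_k^J$ is smooth, and so is the morphism $\ev_\bt : \CG_k^J \rightarrow \CY^\bt$ for all $|\bt| \leq J$.

\subsection{}

For a torsion free sheaf $F$, put $\Delta(F) = \frac 12 \left( \frac {c_1(F)}{\rk F} \right)^2 - \frac {\ch_2(F)}{\rk F}$. Given two such sheaves $F_1,F_2$ of ranks $r_1,r_2$, write:
$$
\frac {c_1(F_1)}{r_1} - \frac {c_1(F_2)}{r_2} = \frac {\alpha + h}r \cdot C_t - \alpha \cdot B_x + \zeta
$$
with $\zeta$ orthogonal to $C_t$ and $B_x$, so that $\zeta^2 \leq 0$. Here $h = \mu(F_1) - \mu(F_2)$, while $\alpha = \mu(F_2|_{C_t}) - \mu(F_1|_{C_t})$. The Riemann--Roch theorem reads:
\begin{equation}
\label{eqn:rr}
-\frac {\chi(F_1,F_2)}{r_1r_2} = \Delta(F_1) + \Delta(F_2) - \frac {\zeta^2}2 + (\alpha + 1 - g) \left( \frac {\alpha+h}r + g_B - 1 \right)
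\end{equation}
We will use two standard facts about torsion free sheaves of bounded rank. First, $\dim \Hom(F_1,F_2)$ is bounded in terms of an upper bound for $\mu_{\max}(F_2) - \mu_{\min}(F_1)$, by the Le Potier--Simpson estimate \cite[Theorems 3.1.4 and 3.3.1]{HL}. Second, $\Delta(F)$ is bounded below in terms of $\mu_{\max}(F) - \mu_{\min}(F)$, by the Bogomolov inequality and the Hodge index theorem.

\begin{lemma}
\label{lem:chi}
Fix $\beta$. Consider exact sequences $0 \rightarrow F \rightarrow E \rightarrow F' \rightarrow 0$ of non-zero torsion free sheaves, with $E \in \CT_k^\beta$ and $|\mu(F) - \mu(F')| \leq \beta$. The four Hom spaces between $F$ and $F'$ have bounded dimension, and $-\chi(F',F) \rightarrow \infty$ uniformly as $k \rightarrow \infty$.
\end{lemma}

\begin{proof} The maximal and minimal slopes of $F$ and $F'$ are bounded, which gives the first claim and a lower bound for $\Delta(F), \Delta(F')$. As $h$ is bounded, an upper bound for \eqref{eqn:rr} bounds $\Delta(F)$, $\Delta(F')$, $\zeta^2$ and $\alpha$. These numbers and $h$ determine $k$.
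\end{proof}

\begin{definition}
A sequence of stacks $\CZ_k$ is \textbf{small} if $2rk - \dim \CZ_k \rightarrow \infty$.
\end{definition}

\begin{proposition}
\label{prop:small}
For fixed $\beta$ and $J$, the following are small:
$$
\CM_k \backslash \CG_k^J, \qquad \CT_k^\beta \backslash \CM_k, \qquad \CU_k^\circ \backslash \CM_k, \qquad (\CU_k \backslash \CU_k^\circ) \cap \CM_k
$$
\end{proposition}

\begin{proof} For any line bundle $L$, the semistable sheaves of fixed determinant with a non-zero traceless map $E \rightarrow E \otimes L$ form a family of dimension $\leq (2r-\epsilon)k$ for large $k$, where $\epsilon > 0$. This is \cite[Theorem B]{OG} (see also \cite{GL}), and it settles the first case.

For the next two, let $E_1,...,E_s$ be the Harder--Narasimhan factors of $E$, in decreasing order of slope, with $s \geq 2$. Deformations of the filtered sheaf $E$ are governed by the groups $\Ext^*(E_j,E_i)$ with $i \leq j$. For such indices, $\Ext^2(E_j,E_i)$ is dual to $\Hom(E_i,E_j(K_S))$, so it has bounded dimension. Hence the stratum of $E$ has dimension at most:
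$$
2rk - \sigma + O(1), \qquad \text{where} \quad \sigma = - \sum_{i<j} \chi(E_i,E_j)
$$
We must show that an upper bound for $\sigma$ bounds $k$. Let $\alpha_{ij},h_{ij},\zeta_{ij}$ be the invariants of the pair $(E_i,E_j)$. If $E \in \CT_k^\beta$, the $h_{ij}$ are bounded and we argue as in Lemma \ref{lem:chi}. If $E \in \CU_k^\circ$, then by \eqref{eqn:rr}, the part of $\sigma$ which involves the $h_{ij}$ equals:
$$
\frac 1r \sum_{l=1}^{s-1} h_{l,l+1} \cdot \chi_l, \qquad \text{where} \quad \chi_l = \sum_{i \leq l < j} r_ir_j(\alpha_{ij} + 1 - g)
$$
The integer $\chi_l$ is $\chi(F,V/F)$, where $F \subset V$ is the restriction of the $l$-th step of the filtration to a general $C_t$. If it were $\leq 0$, the map $B \rightarrow N$ would lift to $P$, by \eqref{eqn:thin}. So $\chi_l \geq 1$, while $h_{l,l+1} > 0$. Therefore, an upper bound for $\sigma$ bounds all of $h_{ij}$, $\alpha_{ij}$, $\zeta_{ij}^2$ and $\Delta(E_i)$, hence also $k$.

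For the last case, let $N_1 \subsetneq N$ be the closed subset over which $P \rightarrow N$ is not finite. An exceptional map either lands in $N_1$ or lifts to $P$. The fibers of $\det : P \rightarrow \Pic(C)$ have dimension $< \dim N$, and the maps $B \rightarrow \Pic(C)$ form countably many families of dimension $g$. So for a fixed set $\bt$ of $J$ points, the values on $\bt$ of exceptional maps lie in a countable union of subvarieties of $N^\bt$ of codimension $\geq J - g$. As $\ev_\bt$ is smooth on $\CG_k^J$, exceptional maps have codimension $\geq J-g$ there. Since $J$ is arbitrary, we conclude by the first case.
\end{proof}

\section{The Lefschetz theorem}
\label{sec:vanish}

\subsection{}

Fix a point $p \in S$, and let $\CM_k^{\leq j} \subset \CM_k$ be the open substack on which:
$$
\dim E|_p \leq r + j
$$
The following result says that the sheaves which are very singular at $p$ carry all the cohomology of low degree.

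\begin{theorem}
\label{thm:vanish}
Fix $n,c,j$. If $k$ is large enough, then:
$$
H^i \left(\CM_k, K \otimes \BQ_{\CM_k^{\leq j}} \right) = 0
$$
for all $i<n$ and all $c$--admissible complexes $K$ on $\CT_k$.
\end{theorem}

\noindent The main case is $j=0$. Let $\tT_k$ be the stack of pairs $(E,\phi)$, where $E \in \CT_k$ is locally free at $p$ and $\phi$ is a basis of $E|_p$. Its stabilizers are unipotent, because the characteristic polynomial of an endomorphism of $E$ is constant on $S$. The locus $\tM_k \subset \tT_k$ of stable sheaves is a scheme.

\begin{proposition}
\label{prop:vanish}
Fix $n,c$. If $k$ is large enough, then $\low(\tM_k,K) \geq n$ for all $c$--admissible complexes $K$ on $\tT_k$.
\end{proposition}

\subsection{}
\label{sub:hull}

We will prove both statements after some preparation. Let $\Sigma \subset S$ be a closed subset. For $E \in M_k$, let $\widehat{E} \subset E^{\vee\vee}$ be the preimage of the part of $E^{\vee\vee}/E$ supported on $\Sigma$. Consider the projective scheme which parametrizes a sheaf in $M_{k-l}$ together with a quotient of length $l$ supported on $\Sigma$. By taking kernels, it maps onto the locus in $M_k$ where $\widehat{E}/E$ has length $\geq l$, and bijectively over the locus where the length is exactly $l$. So the latter loci stratify $M_k$, and the $l$-th one is homeomorphic to:
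\begin{equation}
\label{eqn:hull}
\Big\{ \widehat{E} \in M_{k-l} \text{ locally free along } \Sigma, \quad \widehat{E} \twoheadrightarrow T \text{ of length } l, \text{ supported on } \Sigma \Big\}
\end{equation}
For $x \in \Sigma$, the socle of $T$ at $x$ has dimension $\dim E|_x - r$. Let $R = \BC[[z,w]]$, with maximal ideal $\fm$, and let $Q_{l,j}$ be the variety of length $l$ quotients of $R^r$ whose socle has dimension $\leq j$.

\begin{lemma}
\label{lem:quot}
Fix $n,c,j$. If $l$ is large enough, then $\low(Q_{l,j},K) \geq n$ for all $c$--admissible complexes $K$ on $Q_{l,j}$.
\end{lemma}

\begin{proof} The automorphisms of $R$ which are trivial modulo $\fm^2$ act on $Q_{l,j}$ through a unipotent group, so their orbits are affine spaces. By Rosenlicht's theorem, $Q_{l,j}$ has an invariant stratification whose strata admit geometric quotients. In view of Lemma \ref{lem:low}, it suffices to bound $l$ in terms of $j$ and the dimension $a$ of any orbit.

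Let $T = R^r/G$ be a point of the orbit. Derivations of $R$ map $R$--linearly to $\Hom(G,T)$, and the tangent space to the orbit is the image of $\fm^2\partial_z + \fm^2 \partial_w$. This is a module of length $a$, so $\fm^{a+2}$ annihilates the submodule:
$$
T' = (G + \partial_z G + \partial_w G)/G \ \subset \ T
$$
As $T$ embeds in $j$ copies of the injective hull of $\BC$, we get $\dim T' \leq j \binom{a+3}2$.

On the other hand, choose a local monomial order on $R^r$. The monomials outside the initial module of $G$ form $r$ Young diagrams, one of which has at least $\sqrt{l/r}$ rows or columns. The initial monomial of a partial derivative is the derivative of the initial monomial, whenever the latter derivative is non-zero. So the last box of each row and of each column is an initial monomial of $G + \partial_zG + \partial_wG$. Therefore $\dim T' \geq \sqrt{l/r}$.
\end{proof}

\begin{lemma}
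\label{lem:theta}
Fix $n,c$ and a smooth curve $\Gamma \in |mH|$, with $mH$ very ample. Let $\tM_k^{ss} \subset \tM_k$ be the open set where $E|_\Gamma$ is a semistable bundle. If $k$ is large enough, then $\low(\tM_k^{ss},K) \geq n$ for all $c$--admissible complexes $K$ on $\tM_k^{ss}$.
\end{lemma}

\begin{proof} By Lemma \ref{lem:low}(2), we may fix the determinant of $E$. Let $M \subset M_k$ be the resulting moduli space. By \cite{Li1} and \cite[\S 8.2]{HL}, Donaldson's determinant line bundle $\CL_1$ on $M$ is semiample, and two stable sheaves have the same image under the associated morphism if and only if they have the same double dual and the same cycle of singularities. The length of that cycle is at most $k + O(1)$, by the Bogomolov inequality. Punctual Quot schemes of length $l$ have dimension $rl-1$ (\cite{EL}), so the fibers of the morphism have dimension $\leq rk + O(1)$.

By \cite{Fa}, there are finitely many bundles $F_1,...,F_a$ on $\Gamma$, independent of $k$, such that $E|_\Gamma$ is a semistable bundle if and only if $H^*(\Gamma, E \otimes F_i) = 0$ for some $i$. Each of these conditions is the non-vanishing of a section of a positive power of $\CL_1$ (\cite[\S 8.2]{HL}), and so is any intersection of them. Such an intersection is therefore proper over an affine scheme, with fibers of dimension $\leq rk+O(1)$. Its preimage in $\tM_k$ is affine over it, and has virtual dimension $\geq 2rk - O(1)$. Hence the preimage has $\low \geq rk - c - O(1)$, and we conclude by Mayer--Vietoris.
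\end{proof}

\subsection{}

We now turn to the main argument. Roughly speaking, a sheaf which is unstable on $\Gamma$ has an elementary modification along $\Gamma$ that can be undone in many ways.

\begin{proof}[Proof of Proposition \ref{prop:vanish}] We use induction on $n$, for all $c$ at once. The case $n=0$ is trivial. Assuming the statement for $n$, we must prove that $H^n_c(\tM_k,K) = 0$ for large $k$. Choose a smooth curve $\Gamma \in |mH|$ through $p$, with $mH$ very ample, whose genus $\gamma$ satisfies:
\begin{equation}
\label{eqn:gamma}
\frac {\gamma}{r-1} + (r-1)(\Gamma^2 - 2\gamma) > n + c
\end{equation}
This is possible because $\gamma$ is quadratic in $m$, while $\Gamma^2 - 2\gamma = - \Gamma \cdot K_S - 2$ is linear. Let $\mu$ be the slope of $E|_\Gamma$, and set:
$$
d_0 = \left \lfloor \mu + \frac {r-2}{r-1} \gamma \right \rfloor
$$
Let $\Coh$ be the stack of coherent sheaves on $\Gamma$ of rank $r$ and slope $\mu$. Consider the projective morphism $\pi : \BP \rightarrow \Coh$ whose fiber over $V$ parametrizes $A \in \Pic^{d_0}(\Gamma)$ together with a non-zero map $\psi : V \rightarrow A$ up to scalars. Let $\CZ \subset \Coh$ be its image.

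A bundle $V'$ of rank $a$ has a quotient line bundle of degree $\leq \mu(V') + \frac {a-1}a\gamma$, by \cite{MS}. Applying this to a destabilizing quotient, we see that:
\begin{equation}
\label{eqn:unstable}
\CZ \text{ contains all unstable bundles}
\end{equation}
We will show that $H^n_c$ vanishes for both $K \otimes \BQ_{\Coh \backslash \CZ}$ and $K \otimes \BQ_\CZ$. Let $\CV \subset \Coh$ be the open substack where $\dim \Hom(V,A) \leq n$ for some $A \in \Pic^{d_0}(\Gamma)$. This condition bounds the slopes of the quotient bundles of $V$ from below, so $\CV$ is of finite type. It contains $\Coh \backslash \CZ$.

\begin{claim}
\label{claim:open}
For large $k$, the complex $K' = K \otimes \BQ_{\Coh \backslash \CZ}$ satisfies $\low(\tM_k,K') > n$.
\end{claim}

\noindent By Subsection \ref{sub:tensor}, $K'$ is admissible with a constant independent of $k$. Use the stratification \eqref{eqn:hull} with $\Sigma = \Gamma$. The torsion of $E|_\Gamma$ is $\Tor_1(T,\CO_\Gamma)$, which contains a copy of the socle of $T$. So wherever $K' \neq 0$, this socle has dimension at most some constant $j$. In particular, $T$ is supported at $\leq j$ points, and has length $\geq l/j$ at one of them. Fixing $\widehat{E}$, $\phi$, the support cycle of $T$ and the other summands of $T$, we deduce from Lemmas \ref{lem:quot} and \ref{lem:low}(2) that the strata with $l \geq l_0$ have $\low > n$, for some $l_0$ independent of $k$.

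For $l < l_0$, push $K'$ forward to the space of pairs $(\widehat{E},\phi)$. A non-zero map $\widehat{E} \rightarrow A$ remains non-zero on $E$, so by \eqref{eqn:unstable} the push-forward vanishes outside $\tM_{k-l}^{ss}$. On $\tM_{k-l}^{ss}$, it is admissible with a constant independent of $k$. This follows from Lemma \ref{lem:push}, with $\CW$ the stack of bundles on the curve $l_0\Gamma$ which are semistable on $\Gamma$, and $\CW'$ the stack of their length $l$ quotients supported away from $p$. Claim \ref{claim:open} now follows from Lemma \ref{lem:theta}.

\begin{claim}
\label{claim:inj}
For large $k$, the group $H^n_c(\tM_k, K \otimes \BQ_\CZ)$ injects into $H^n_c(\CP_0,K)$, where $\CP_0 = \tM_k \times_{\Coh} \BP$.
\end{claim}

\noindent Let $\CC \in D^{\geq 0}$ be the cone of $\BQ_\CZ \rightarrow \pi_*\BQ$. We need $H^{n-1}_c(\tM_k,K \otimes \CC) = 0$. Outside $\CV$, each fiber of $\pi$ maps onto $\Pic^{d_0}(\Gamma)$, with fibers that are projective spaces of dimension $\geq n$. Hence for $i \leq n$, the natural map from the constant sheaf with stalk $H^i(\Pic^{d_0}(\Gamma) \times \BC\BP^\infty)$ to $R^i\pi_*\BQ$ has bounded kernel and cokernel. So the cohomology sheaves of $\CC$ in degrees $\leq n$ are built from constant sheaves and bounded sheaves, and Subsection \ref{sub:tensor} shows that their tensor products with $K$ are admissible, with a constant independent of $k$. The induction hypothesis applies to each of these products, which proves Claim \ref{claim:inj}.

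\medskip

\noindent It remains to show that $H^n_c(\CP_0,K) = 0$. Let $\CP = \tT_k \times_{\Coh} \BP$ be the stack of all quadruples $(E,\phi,A,\psi)$. For a subsheaf $F \subset E$, let $\e(F)$ be $0$ if $\psi|_F = 0$, and $1$ otherwise. For $u \in [0,1]$, define:
$$
\nu_u(F) = r \Big(\deg F - u \, \e(F) \, \Gamma \cdot H \Big) - \rk F \Big(\deg E - u \, \Gamma \cdot H \Big)
$$
Let $\CP_u \subset \CP$ be the open substack where $\nu_u(F) \leq 0$ for all $F$. It lies over $\CT_k^\beta$ with $\beta = \Gamma \cdot H$. For $u=0$, we recover the previous definition. For $u=1$, the condition is that $E' = \ker \psi$ be semistable, or equivalently stable, since $r$ divides $\Gamma \cdot H = 2rm$.

\begin{claim}
\label{claim:p1}
We have $\low(\CP_1,K) > n$.
\end{claim}

\noindent Write $\text{Im }\psi = A(-\delta)$ for an effective divisor $\delta$, and stratify by $\deg \delta$. Each stratum maps to the product of a symmetric power of $\Gamma$ and a moduli space of stable sheaves, so by Lemma \ref{lem:low} we may fix $\delta$ and $E'$. As $E' \subset E \subset E'(\Gamma)$, the sheaf $E$ then corresponds to an invertible subsheaf:
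$$
A' = E/E' \ \subset \ G = E'(\Gamma)|_\Gamma
$$
of degree $d_0 - \deg \delta$. The sheaf $G$ is locally free at $p$, and $E$ is locally free at $p$ precisely when $A'|_p \rightarrow G|_p$ is non-zero. Let us also fix the image of this map, a line in $G|_p$, and let $Q$ be the scheme of the remaining choices of $A'$. Since $\deg G = r\mu + (r-1)\Gamma^2$, the virtual dimension of $Q$ is at least:
\begin{align*}
\gamma + \chi(A',G) - 1 - (r-1) &= (r-1)(\Gamma^2 - \gamma) - r(\deg A' - \mu) \\
&\geq \frac {\gamma}{r-1} + (r-1)(\Gamma^2 - 2\gamma)
\end{align*}
Moreover, $Q$ is affine. Indeed, choose a map from $G$ to a line bundle $L$ which is non-zero on the fixed line. It identifies $A'$ with $L(-\delta')$, for an effective divisor $\delta'$ on $\Gamma \backslash p$. So $Q$ parametrizes $\delta'$ together with a lift $L(-\delta') \rightarrow G$, and is affine over a symmetric power of the affine curve $\Gamma \backslash p$. The choices of $\phi$ form a $PGL_r$--torsor over $Q$, which is again affine. Claim \ref{claim:p1} follows from Lemma \ref{lem:low}(4) and \eqref{eqn:gamma}.

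\begin{claim}
\label{claim:wall}
For large $k$, the group $H^n_c(\CP_u,K)$ does not depend on $u \in [0,1]$.
\end{claim}

\noindent Since degrees are integers, $\CP_u$ only changes at a finite set of values of $u$. This set is independent of $k$, and by coprimality it contains neither $0$ nor $1$. Fix such a value $u$, a small $\eta > 0$ and a sign $\pm$. We will show that:
\begin{equation}
\label{eqn:wall}
\low(\CP_u \backslash \CP_{u \pm \eta},K) \rightarrow \infty \qquad \text{as } k \rightarrow \infty
\end{equation}
uniformly in $K$. The locus in question consists of the points of $\CP_u$ which have a \textbf{critical} subsheaf $F$. By this we mean that $0 < \rk F < r$ and $\nu_u(F) = 0$, with $\e(F) = 0$ if the sign is $+$, and $\e(F) = 1$ if the sign is $-$. The inequality $\nu_u \leq 0$ implies that saturations of critical subsheaves are critical. The same goes for sums if the sign is $+$, and for intersections if the sign is $-$. So there is a distinguished saturated critical subsheaf $F$: the largest one for $+$, and the smallest one for $-$.

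Order Hilbert polynomials first by rank (increasing for $+$, decreasing for $-$), and then by their values at large integers. Then $F$ is the unique critical subsheaf with maximal Hilbert polynomial. Critical subsheaves with a given Hilbert polynomial form a closed subset of the relative Quot scheme over $\CP_u$; for the sign $-$, this is because $\e(F) = 1$ is forced by the rank and degree. Hence the Hilbert polynomial of $F$ stratifies our locus, and each stratum is the image of a proper bijective morphism from the stack which also remembers $F$. We replace the stratum by this stack.

Put $F' = E/F$, and stratify further by the dimension of $F'|_p$. Each stratum maps to the stack $\CB$ which parametrizes the following data: the sheaves $F$, $F'$ and $A$, the map induced by $\psi$ on $F'$ (for $+$) or on $F$ (for $-$), and the exact sequence:
\begin{equation}
\label{eqn:local}
0 \rightarrow \Tor_1(F',\BC_p) \rightarrow F|_p \rightarrow \BC^r \rightarrow F'|_p \rightarrow 0
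\end{equation}
obtained from $\phi$. An automorphism of these data is trivial on $F'|_p$, so it is unipotent on $F'$. It is then unipotent on $F$ by \eqref{eqn:local}, and trivial on $A$. By Lemma \ref{lem:chi}, the stabilizers on the image in $\CB$ are thus unipotent of bounded dimension.

Belonging to $\CP_u$ and having $F$ as distinguished subsheaf can be tested on the subsheaves that contain $F$ or are contained in $F$, so these conditions depend only on the point of $\CB$. Let $F^\bullet = F$ for the sign $+$, and $F^\bullet = [F \rightarrow A]$ in degrees $0$ and $1$ for the sign $-$. The possible pairs $(E,\psi)$ are classified by $\Ext^1(F',F^\bullet)$, with automorphisms $\Hom(F',F^\bullet) \subset \Hom(F',F)$. The first map of \eqref{eqn:local} imposes at most $r^2$ affine linear conditions on the extension class, and the compatible bases $\phi$ form an affine space. Therefore, each non-empty fiber over $\CB$ is the quotient, by a vector group of bounded dimension, of a smooth affine variety of dimension at least:
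$$
\dim \Ext^1(F',F^\bullet) - r^2 \geq - \chi(F',F) + \chi(F',A) - r^2
$$
(the group $\Ext^3(F',F^\bullet)$ vanishes, as $\Ext^2(F',A) = 0$ by Serre duality). The right-hand side tends to infinity by Lemma \ref{lem:chi}, since $\chi(F',A)$ is bounded. Now Lemma \ref{lem:low} gives \eqref{eqn:wall}. This proves Claim \ref{claim:wall}, and with it the Proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanish}] Pull $K$ back to $M_k$. Since $M_k$ is projective and $\CM_k = [M_k/\BG_m]$, it suffices to prove that $\low(M_k^{\leq j},K) \geq n$. Use the stratification \eqref{eqn:hull} with $\Sigma = \{p\}$. The $l$-th stratum of $M_k^{\leq j}$ maps to $M_{k-l}$ with fibers $Q_{l,j}$, so Lemma \ref{lem:quot} takes care of all $l \geq l_0$, for some $l_0$ independent of $k$.

For $l<l_0$, we may add a basis of $\widehat{E}|_p$ to the data, which by Lemma \ref{lem:low}(3) changes $\low$ by a constant. By Lemma \ref{lem:push} for $\CW = BGL_r(\CO_S/\fm_p^{l_0})$, the push-forward of $K$ along the map which forgets $T$ is an admissible complex on $\tT_{k-l}$, with a constant independent of $k$. We conclude by Proposition \ref{prop:vanish}.
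\end{proof}

\section{The cohomology of framed sheaves}
\label{sec:hecke}

\subsection{}

Let $\bt \subset B$ be a non-empty finite set, $D = \bt \times C$, and let $V$ be a bundle on $D$ whose restriction to each component lies in $N$. For any stack $\CX$ over $\CT_k$, write:
$$
\CX(V) = \CX \times_{\CY^\bt} \{V\}
$$
Thus $\CT_k(V)$ parametrizes sheaves together with a \textbf{framing} $E|_D \cong V$. It has virtual dimension $\geq 2rk - O(1)$, and $\dim \CX(V) \leq \dim \CX + |\bt|$. By Lemma \ref{lem:depth} and Proposition \ref{prop:small}, restriction gives isomorphisms:
\begin{equation}
\label{eqn:same}
H^i(\CT_k^\beta(V)) \cong H^i(\CM_k(V)) \cong H^i(\CG_k^J(V))
\end{equation}
as soon as $k$ is large in terms of $i$, $\beta$, $J$ and $|\bt|$.

A family $E$ of framed sheaves over a connected space $T$ descends to the space obtained from $T \times S$ by collapsing $T \times \{x\}$ for every $x \in D$. So apart from a class pulled back from $S$, its Chern character lies in $H^{>0}(T) \otimes H^*(S,D)$. The \textbf{tautological classes} are the slant products:
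$$
\tau_i(\xi) = \ch_i(E)/\xi \ \in \ H^{2i-a}(T), \qquad \xi \in H_a(S,D), \quad a < 2i
$$
Let $\BA$ be the free graded-commutative algebra on the symbols $\tau_i(\xi)$, linear in $\xi$.

\begin{theorem}
\label{thm:framed}
Fix $n,J$. If $k$ is large enough, then for all $\bt$ with $1 \leq |\bt| \leq J$ and all $V$ as above, the homomorphism $\BA \rightarrow H^*(\CM_k(V))$ is bijective in degrees $<n$.
\end{theorem}

\subsection{}

The proof is given at the end of this Section. For $p \notin D$, consider the Hecke correspondence:
$$
\CM_k \xleftarrow{\ \pi_- \ } \fZ = \Big\{ E \supset E' \text{ such that } E/E' \cong \BC_p \Big\} \xrightarrow{\ \pi_+ \ } \CM_{k+1}
$$
and let $\ell \in H^2(\fZ)$ be the Chern class of the line $E/E'$. Both maps are projectivizations of coherent sheaves (\cite{ES}, \cite[\S 4]{W}). The fiber of $\pi_-$ is the space of one-dimensional quotients of $E|_p$. The fiber of $\pi_+$ is the space of lines in $\Ext^1(\BC_p,E')$, a vector space of dimension $\dim E'|_p - r$. Note that $E|_D = E'|_D$.

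\begin{proposition}
\label{prop:hecke}
There is a constant $k_0(p,n,J)$ such that for $k \geq k_0$ and $|\bt| \leq J$, every class $\delta \in H^{<n}(\CM_k(V))$ satisfies an equation on $\fZ(V)$ of the form:
\begin{equation}
\label{eqn:hecke}
\pi_-^*\delta = \sum_{a \geq 0} \ell^a \cdot \pi_+^* \delta_a, \qquad \delta_a \in H^{<n}(\CM_{k+1}(V))
\end{equation}
\end{proposition}

\begin{proof} Let $K$ be the direct image of $\BQ$ under $\{V\} \rightarrow \CY^\bt$. This map is a $\BG_m^\bt$--torsor followed by a locally closed embedding, so $K \in \pD^{\geq - |\bt|}$. By Lemma \ref{lem:example}, $K$ is $(J \dim N)$--admissible. For any $\CX$ there is a natural map $H^*(\CX,K) \rightarrow H^*(\CX(V))$, and it is an isomorphism for $\CX = \CG_k^J$ by smooth base change. By Lemma \ref{lem:depth} and \eqref{eqn:same}, it is an isomorphism in degrees $<n$ for $\CX = \CM_k$, if $k$ is large. So it suffices to prove \eqref{eqn:hecke} for cohomology with coefficients in $K$.

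The powers of $\ell$ define a morphism of complexes on $\CM_{k+1}$:
$$
\bigoplus_{a=0}^n \BQ[-2a] \longrightarrow \pi_{+*}\BQ
$$
By the description of the fibers of $\pi_+$, the only cohomology sheaves of its cone in degrees $\leq n$ are the sheaves $\BQ_{\CM_{k+1}^{\leq a}}$, in degrees $2a-1$. Tensor with $K$. By Theorem \ref{thm:vanish}, the cone then has no hypercohomology in degrees $<n$ when $k$ is large. Hence every class in $H^{<n}(\fZ,K)$ has the form of the right-hand side of \eqref{eqn:hecke}.
\end{proof}

\subsection{}

Next, we relate framed sheaves to Hilbert schemes. Let $F = \CO(-mH)^{\oplus r-1}$. If $m \geq m_0$, for a constant $m_0$ which we may take independent of $V$, there is an exact sequence:
\begin{equation}
\label{eqn:on d}
0 \rightarrow F|_D \rightarrow V \rightarrow V'' \rightarrow 0
\end{equation}
with $V''$ a line bundle. Fix one. Let $\CH_k$ be the space of rank 1 torsion free sheaves $I$, with $F \oplus I \in \CT_k$, together with a framing $I|_D \cong V''$. Writing $I = \det I \otimes I_Z$ gives:
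$$
\CH_k \cong \Pic^0(B,\bt) \times \Hilb^l(S \backslash D), \qquad l = k + O(1)
$$
where $\Pic^0(B,\bt)$ parametrizes line bundles of degree $0$ trivialized on $\bt$. Let $\CH_k^\circ \subset \CH_k$ be the open set where:
\begin{equation}
\label{eqn:open}
H^0(S, I(K_S + D + mH)) = 0
\end{equation}
Finally, let $\CX_k$ be the space of extensions:
\begin{equation}
\label{eqn:serre}
0 \rightarrow F \rightarrow E \rightarrow I \rightarrow 0
\end{equation}
with $I \in \CH_k^\circ$, together with an identification of their restriction to $D$ with \eqref{eqn:on d}. It maps to $\CT_k^\beta(V)$, for a constant $\beta$ which depends only on $m$.

\begin{lemma}
\label{lem:hilb}
Fix $m,n,J$. If $k$ is large enough, then $\BA \rightarrow H^*(\CX_k)$ is bijective in degrees $<n$.
\end{lemma}

\begin{proof} Condition \eqref{eqn:open} says that $\Ext^2(I,F(-D)) = 0$, while $\Hom(I,F(-D)) = 0$ for reasons of slope. So $\CX_k$ is an affine bundle over $\CH_k^\circ$, modeled on $\Ext^1(I,F(-D))$. If \eqref{eqn:open} fails, then $Z$ lies on a curve from a bounded family. Subschemes of length $l$ supported on a given curve form a variety of dimension $l$, so $\CH_k \backslash \CH_k^\circ$ has codimension $\geq l - O(1)$. As $E$ and $I$ have the same tautological classes, it remains to prove the Lemma for $\CH_k$.

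Put $U = S \backslash D$, so that $H_a(S,D) \cong H^{4-a}(U)$. The classes $\tau_1(\xi)$ freely generate the cohomology of $\Pic^0(B,\bt)$. On $\Hilb^l(U)$, the remaining tautological classes generate the same algebra as the classes:
\begin{equation}
\label{eqn:lqw}
\text{pr}_* \left( \ch_i(\CO_Z) \cdot \omega \right), \qquad i \geq 2, \quad \omega \in H^*(U)
\end{equation}
of degree $2(i-2) + \deg \omega$, where $Z$ is now the universal subscheme. By G\"ottsche and Soergel \cite{GS}, we have:
\begin{equation}
\label{eqn:gs}
\bigoplus_{l \geq 0} H^*(\Hilb^l(U)) \, z^l \cong \Sym \left( \bigoplus_{j \geq 1} H^*(U)[2-2j] \, z^j \right)
\end{equation}
Thus $\BA$ and $H^*(\CH_k)$ have the same dimension in each degree $<n$ when $l$ is large. So we only need to know that the classes \eqref{eqn:lqw} generate $H^*(\Hilb^l(U))$.

For projective surfaces, this is a theorem of Li, Qin and Wang \cite{LQW}. To reduce to that case, note that \eqref{eqn:gs} comes from a decomposition of complexes on the symmetric product, so it is compatible with restriction to analytic open subsets. In particular, we may replace $U$ by $B_0 \times C$, where $B_0$ is the complement in $B$ of small closed disks around $\bt$. The double $B'$ of $B_0$ is a compact Riemann surface which retracts onto the closure of $B_0$. So $H^*(B' \times C) \rightarrow H^*(B_0 \times C)$ is surjective, and by \eqref{eqn:gs}, so is the restriction map between the cohomology rings of the Hilbert schemes.
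\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:framed}] Take $m = m_0$. The isomorphism of Lemma \ref{lem:hilb} factors through $H^{<n}(\CT_k^\beta(V))$, so injectivity follows from \eqref{eqn:same}.

For surjectivity, fix $J+1$ points on distinct fibers of $S \rightarrow B$. Assume that $k$ is large enough for \eqref{eqn:same}, and exceeds $k_0(p,n,J)$ for each of these points $p$. We impose no further condition on $k$. Given $\bt$ and $V$, one of our points, say $p_1$, lies outside $D$. Let $\delta \in H^{<n}(\CM_k(V))$.

Choose $m$ very large compared to $k$. The maps $F \rightarrow E$ which restrict on $D$ to the first map of \eqref{eqn:on d} then form an affine bundle over the smooth variety $\CG_k^J(V)$, and they can take arbitrary values at any $n$ points outside $D$. Let $T_0$ be the open subset of this bundle where the cokernel is torsion free. At a point outside $T_0$, the map $F \rightarrow E$ drops rank along a curve disjoint from $D$, hence along some fiber $C_t$. Dropping rank at a point where $E$ is locally free is a condition of codimension 2. Testing at $n$ points of $C_t$, we see that the complement of $T_0$ has codimension $\geq 2n-1$. So it suffices to prove that $\delta$ is a polynomial in tautological classes on $T_0$.

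On $T_0$ we have a family of extensions $0 \rightarrow F \rightarrow E_0 \rightarrow I_0 \rightarrow 0$. Given points $p_1,...,p_s \notin D$, not necessarily distinct, define a tower:
$$
T_s \rightarrow ... \rightarrow T_1 \rightarrow T_0, \qquad T_a = \BP_{T_{a-1}} \left( I_{a-1}|_{p_a} \right)
$$
where $I_a \subset I_{a-1}$ is the kernel of the universal length 1 quotient at $p_a$. Let $E_a \subset E_0$ be the preimage of $I_a$, and let $\ell_a$ be the Chern class of the line $I_{a-1}/I_a$. We choose the points as follows. Take a finite set $\Pi \subset S \backslash D$ which lies on no curve numerically equivalent to $c_1(I_0) + K_S + D + mH$, such as a large grid. Repeat the point $p_1$ many times, and then list the points of $\Pi$. With enough repetitions, Proposition \ref{prop:hecke} applies at every step, and it gives an equation on $T_s$:
$$
\delta = \sum \ell_1^{a_1} ... \, \ell_s^{a_s} \cdot \delta_{a_1,...,a_s}(E_s), \qquad \delta_{a_1,...,a_s} \in H^{<n}(\CM_{k+s}(V))
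$$
With enough repetitions, \eqref{eqn:same} and Lemma \ref{lem:hilb} also apply to $k+s$ and the present value of $m$. By the choice of $\Pi$, the sheaves $I_s$ satisfy \eqref{eqn:open}, so the family $E_s$ is induced by a morphism:
$$
T_s \rightarrow \CX_{k+s} \rightarrow \CT_{k+s}^\beta(V)
$$
Each $\delta_{a_1,...,a_s}$ extends to the last space, and so becomes a polynomial in the tautological classes of $E_s$ on the middle one. These classes differ from those of $E_0$ by polynomials in $\ell_1,...,\ell_s$. We conclude that on $T_s$, the class $\delta$ is a polynomial in $\ell_1,...,\ell_s$ and the tautological classes of $E_0$.

It remains to push this identity down to $T_0$, as in \cite{Univ}. A two-term locally free resolution of $I_{a-1}$ presents $T_a$ as the zero locus of a section of a bundle of some rank $w$, on a $\BP^w$--bundle over $T_{a-1}$. Multiplying by the localized Euler class and integrating along the fibers defines an $H^*(T_{a-1})$--linear map $H^*(T_a) \rightarrow H^*(T_{a-1})$. It sends $1$ to $1$, and $\ell_a^i$ to the $i$-th Segre class of the derived restriction of $I_{a-1}$ to $T_{a-1} \times \{p_a\}$. That class does not change if we move $p_a$ into $D$, where $I_{a-1}$ is framed, so it vanishes for $i>0$. Applying these maps in turn sets all the $\ell_a$ to zero, and expresses $\delta$ on $T_0$ as a polynomial in tautological classes.
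\end{proof}

\section{The space of maps}
\label{sec:maps}

\subsection{}

Theorem \ref{thm:framed} controls the sheaves which are stable on finitely many given fibers. To pass to all fibers, consider the following general situation. Let $Y$ be a manifold, $Z \subset Y$ a closed finite union of submanifolds of real codimension $\geq 4$, and $y \in Y \backslash Z$. Let $X$ be a connected oriented manifold with a $C^\infty$ map:
$$
X \times B \rightarrow Y, \qquad (x,t) \mapsto f_x(t)
$$
such that $f_x(b) = y$ for all $x$. Let $\Omega$ be the component of the space $\Map_*(B,Y)$ of based maps which contains the $f_x$. For a compact subset $A \subset B$, write:
$$
\Omega_A = \Big\{ f \in \Omega \text{ such that } f(A) \cap Z = \emptyset \Big\}
$$
and let $X_A \subset X$ be its preimage. Finally, let $\Conf_j$ be the space of ordered $j$--tuples of distinct points of $B \backslash b$, and set:
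$$
\Sigma_j = \Big\{ (x,t_1,...,t_j) \in X \times \Conf_j \text{ such that } f_x(t_i) \in Z \text{ for all } i \Big\}
$$

\begin{proposition}
\label{prop:sieve}
Let $J = 5(n+2)$, and assume that:

\begin{enumerate}

\item for all $j \leq J$, the set $\Sigma_j$ is a finite union of manifolds of dimension $\leq \dim X - 2j$

\item for all $\bt \subset B \backslash b$ with $0 \leq |\bt| \leq J$, the map $X_\bt \rightarrow \Omega_\bt$ is a homology isomorphism in degrees $<J$

\end{enumerate}

\noindent Then $X_B \rightarrow \Omega_B$ is a homology isomorphism in degrees $<n$.
\end{proposition}

\begin{proof} We first approximate $\Omega$ by manifolds. Replacing $Y$ by a tubular neighborhood, we may assume that it is open in $\BR^q$. Embed $X$ as a closed submanifold of some $\BR^a$, and extend $f_x$ smoothly to a family of based maps $B \rightarrow \BR^q$ indexed by $x \in \BR^a$. Embed $B$ in a Euclidean space. For $m \geq J$, let $X^m$ be the set of pairs $(x,h)$ such that $f_x + h \in \Omega$, where $x \in \BR^a$ and $h : B \rightarrow \BR^q$ is a polynomial map of degree $\leq m$ which vanishes at $b$. We get closed embeddings of oriented manifolds:
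\begin{equation}
\label{eqn:chain}
X \subset X^J \subset X^{J+1} \subset ...
\end{equation}
Each $X^m$ satisfies hypothesis (1), as evaluation at $j \leq J$ points of $B \backslash b$ is a submersion. By \cite{Pa}, an open subset of a Banach space is weakly equivalent to the direct limit of its intersections with an increasing sequence of finite-dimensional subspaces with dense union. Hence $\varinjlim H_*(X^m_A) = H_*(\Omega_A)$ for all $A$.

For a complex of sheaves $\CF$ on $X$, no longer assumed constructible, put:
$$
\BH_i(X,\CF) = H_c^{\dim X - i}(X,\CF)
$$
and likewise on $X^m$. If $O$ is open, then $\BH_i(X,\BQ_O) = H_i(O)$. The sheaves defined below commute with restriction along \eqref{eqn:chain}, so Thom classes give maps:
$$
\BH_*(X,\CF) \longrightarrow \varinjlim \BH_*(X^m,\CF)
$$
We say that $\CF$ is \textbf{$s$--good} if the corresponding relative groups vanish in degrees $<s$. We will show that $\BQ_{X_B}$ is $(n+2)$--good.

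Let $\pi : \Sigma_1 \rightarrow X$ be the projection, which is proper, and let $\CA = R^0\pi_*\BQ$. Wedging with the section $1$ of $\CA$ gives an exact sequence:
\begin{equation}
\label{eqn:koszul}
0 \rightarrow \BQ_{X_B} \rightarrow \BQ \rightarrow \CA \rightarrow \wedge^2 \CA \rightarrow ... \rightarrow \wedge^{n+1} \CA \rightarrow \CR \rightarrow 0
\end{equation}
with $\CR \subset \wedge^{n+2}\CA$. We claim that, for $j \leq J$:
\begin{equation}
\label{eqn:support}
\text{a sheaf whose stalks vanish outside the image of } \Sigma_j \text{ has } \BH_{<2j} = 0
\end{equation}
Indeed, such a sheaf is a filtered union of iterated extensions of sheaves $\BQ_W$, where $W$ is locally compact and contained in that image. By (1), the Hausdorff dimension of $W$ is $\leq \dim X - 2j$, and therefore so is its cohomological dimension. In particular, $\CR$ is $2(n+2)$--good.

Now let $j \leq n+1$, and let $\pi_j$ be the $j$-th fiber power of $\pi$. The sheaf $\wedge^j\CA$ is the degree 0 cohomology sheaf of the sign--isotypic part of $\pi_{j*}\BQ$. The other cohomology sheaves lie in degrees $\leq 2j$, and vanish wherever the fiber of $\pi$ is finite, in particular outside the image of $\Sigma_J$. Moreover, the diagonals do not contribute to the sign--isotypic part. So by \eqref{eqn:support}:
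$$
\BH_i(X,\wedge^j \CA) \cong H_c^{\dim X - i}(\Sigma_j)^{\text{sign}} \qquad \text{for } i \leq J
$$
Consider the Leray spectral sequence of $\Sigma_j \rightarrow \Conf_j$. The fiber over $\bt = (t_1,...,t_j)$ is the complement of $X_{t_1} \cup ... \cup X_{t_j}$. Its constant sheaf has a left resolution by sums of the sheaves $\BQ_{X_{\bt'}}$ with $\bt' \subset \bt$, so it is $J$--good by (2). As $\Conf_j$ has dimension $2j$, and direct limits commute with stalks and with $H_c^*$, it follows that $\wedge^j\CA$ is $(J-2j)$--good.

An $s$--good term in position $j$ of the resolution \eqref{eqn:koszul} only contributes to the relative groups of $\BQ_{X_B}$ in degrees $\geq s-j$. Since $J - 3j \geq n+2$, we are done.
\end{proof}

\subsection{}

We will apply this to a manifold which approximates $\CY$, so let us record the topology of this stack.

\begin{lemma}
\label{lem:y}
The stack $\CY$ is simply connected. Its cohomology is freely generated by the slant products $\ch_1/[\emph{pt}]$ and $\ch_i/\xi$ of the universal sheaf, where $i \geq 2$ and $\xi$ runs over a basis of $H_*(C)$.
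\end{lemma}

\begin{proof} The first claim holds because $\CY$ is smooth, and $N \times B\BG_m$ is a simply connected dense open substack. If the determinant is not fixed, Heinloth \cite{He} proved that the cohomology is freely generated by the above classes together with $H^1(\Pic^d(C))$. The determinant map to $\Pic^d(C)$ becomes a product after base change by an isogeny, so it remains to see that the monodromy on $H^*(\CY)$, which has finite order, is trivial. Stratify $\CY$ by the length of the torsion subsheaf. Up to homotopy, each stratum is fibered over a stack of torsion sheaves, with fiber a stack of bundles of fixed determinant. The monodromy acts trivially on the base, and on the cohomology of the fiber by \cite{AB}. Hence it is unipotent on $H^*(\CY)$, and therefore trivial.
\end{proof}

\subsection{}
\label{sub:fiberwise}

We also need the following remark. Let $q : W \rightarrow N'$ be a submersion of complex manifolds, of relative dimension $s$, and let $W \rightarrow W'$ be a map over $N'$ to a Serre fibration. If the map is a homology isomorphism in degrees $\leq n$ on every fiber, then it is a homology isomorphism in degrees $<n$.

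To see this, use a good cover to reduce to the case when $N'$ is a ball. The classes in $H^{\leq n}(W')$ then define a morphism from $q_!\BQ[2s]$ to the constant complex $\bigoplus_{i \leq n} H_i(W')[i]$. By hypothesis, it is an isomorphism on the cohomology of all stalks in degrees $\geq -n$. Taking $H_c^*(N',-)$ gives the claim.

\begin{proof}[Proof of Theorem \ref{thm:main}] We may fix $e$, and let $k \rightarrow \infty$. Put $J = 5(n+2)$. Let $V_b$ be the bundle on $C_b$ given by $y \in N$, and consider the smooth variety:
$$
X = \CG_k^{J+1}(V_b)
$$
It is connected for large $k$, by Theorem \ref{thm:framed} and \eqref{eqn:same}. All lower bounds on $k$ in this proof will be independent of $y$.

Choose an open substack $[Q/GL_a] \subset \CY$, with $Q$ smooth and quasi-projective, which contains the image of $X \times B$ and whose complement has very large codimension. Let:
$$
Y = (Q \times \St)/GL_a
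$$
where $\St$ is the variety of injective linear maps from $\BC^a$ to a space of very large dimension. Then $Y \rightarrow \CY$ is as highly connected as we wish, and $X \times B \rightarrow \CY$ lifts to a $C^\infty$ map to $Y$ which is constant on $X \times \{b\}$. Let $Y^\circ \subset Y$ be the preimage of $N \times B\BG_m$, and $Z = Y \backslash Y^\circ$. By \eqref{eqn:codim} and the smoothness of the maps $\ev_\bt$, we are in the situation of Proposition \ref{prop:sieve}, and its hypothesis (1) holds.

Let us check hypothesis (2), writing $\bt' = \bt \sqcup \{b\}$. The factor $B\BG_m$ defines a $\BG_m$--torsor over $Y^\circ$, whose total space is a fiber bundle over $N$ with fiber $\St$. Evaluating at the points of $\bt$ gives compatible $\BG_m^\bt$--torsors over $X_\bt$ and $\Omega_\bt$. By the Gysin sequence, it suffices to compare their total spaces. The first is smooth over $N^\bt$, and the second is a Serre fibration over $N^\bt$. By Subsection \ref{sub:fiberwise}, it suffices to compare their fibers, in a range of degrees which depends only on $J$.

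A fiber of the first space is $\CG_k^{J+1}(V)$, for a framing $V$ on $D = \bt' \times C$. The corresponding fiber of the second consists of the maps in $\Omega$ which send each point of $\bt$ to a given copy of $\St$. It also carries a framed family, hence tautological classes, which pull back to those on $\CG_k^{J+1}(V)$. In our range of degrees, it is equivalent to a component of $\Map_*(B/\bt',Y)$. By Lemma \ref{lem:y}, $Y$ is simply connected, and in our range it is rationally a product of Eilenberg--MacLane spaces. Components of based mapping spaces from a finite complex to a simply connected space are nilpotent, and their formation commutes with rationalization (\cite[Chapter II]{HMR}). So by \cite{Th}, the cohomology of our component is freely generated by the slant products of positive degree of the generators of $H^*(\CY)$ with $H_*(B,\bt')$. Since:
$$
H_*(B,\bt') \otimes H_*(C) = H_*(S,D)
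$$
these are exactly the generators $\tau_i(\xi)$ of $\BA$. Hypothesis (2) now follows from Theorem \ref{thm:framed} and \eqref{eqn:same}.

We conclude that $X_B \rightarrow \Omega_B$ is a homology isomorphism in degrees $<n$. Let $R \subset \Mor_\kappa(B,N)$ be the open subscheme which corresponds to $\CU_k \cap \CG_k^{J+1}$ under \eqref{eqn:u}, and let $R_y \subset R$ be the subscheme of maps sending $b$ to $y$. Since $Y^\circ \rightarrow N \times \BC\BP^\infty$ is highly connected, the map $X_B \rightarrow \Omega_B$ is identified in our range with:
$$
R_y \times \Pic^{\deg L}(B) \longrightarrow \Map_{*,\kappa}(B,N) \times \Map_{*,\deg L}(B,\BC\BP^\infty)
$$
This is the product of the natural inclusion with a homotopy equivalence of tori. Hence $R_y \rightarrow \Map_{*,\kappa}(B,N)$ is a homology isomorphism in degrees $<n$, for all $y$. Evaluation at $b$ is a smooth morphism $R \rightarrow N$, so by Subsection \ref{sub:fiberwise}, the map $R \rightarrow \Map_\kappa(B,N)$ is a homology isomorphism in degrees $<n-1$.

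Finally, by Proposition \ref{prop:small}, the intersection $R \cap \Mor_\kappa^\circ(B,N)$ has small complement both in $R$ and in $\Mor_\kappa^\circ(B,N)$, and likewise for based maps. All these schemes have virtual dimension $\geq 2rk - O(1)$, so Lemma \ref{lem:depth} allows us to replace $R$ by $\Mor_\kappa^\circ(B,N)$ in both homology isomorphisms. As $n$ is arbitrary, they are those of the Theorem. By the same bound on the virtual dimension, $R$ meets every irreducible component of $\Mor_\kappa^\circ(B,N)$. Since $R$ is smooth, connected and of the expected dimension, $\Mor_\kappa^\circ(B,N)$ is irreducible of the expected dimension.
\end{proof}

\end{document}
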